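\documentclass[12pt]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[left=1in,top=1in,right=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{rem}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{E}}
\newcommand{\qea}{q_{\mathrm{EA}}}

\title[Pure states of the EA model in a random magnetic field]{Poisson-Dirichlet statistics of the pure states \\ of the Edwards-Anderson model \\ in a random magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Spin Glasses, Edwards-Anderson Model, Metastates, Poisson-Dirichlet Distribution}
\subjclass[2020]{Primary: 82B44, 60K35, 60G55}

\begin{document}

\begin{abstract}
We study the Edwards-Anderson spin glass on $\Z^d$ with Gaussian nearest-neighbor couplings and a Gaussian magnetic field, possibly zero.
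We prove that, in every dimension and at every positive temperature, the Gibbs state drawn from a periodic metastate is of one of three kinds.
It is pure, or its decomposition into pure states has no atom, or it is a countable mixture with Poisson-Dirichlet weights that are independent of the disorder and of the states.
In the last case the free energies of the pure states form, after a random recentering, a Poisson process with exponential density, as the energies do in the Random Energy Model.
This establishes the law proposed for this model by Arguin, Newman and Stein. No perturbation of the Hamiltonian is used.
It follows that a replica symmetry breaking with one or two steps can only be a Ruelle cascade.
\end{abstract}

\maketitle

\section{Introduction and main results}
Let $d\geq 2$ and let $\Lambda_L=(\Z/L\Z)^d$. The Hamiltonian of the Edwards-Anderson (EA) model in a random magnetic field of strength $h\geq 0$ is
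\begin{equation}
\label{eqn: H}
H_L(\sigma)=\sum_{\{x,y\}} J_{xy}\sigma_x\sigma_y+h\sum_{x} g_x\sigma_x\ , \qquad \sigma\in\{-1,+1\}^{\Lambda_L},
\end{equation}
where the first sum is over nearest neighbors and the $J_{xy}$ and $g_x$ are IID standard Gaussians.
Fix $\beta>0$, let $G_L$ be the Gibbs measure proportional to $\exp\beta H_L$, and write $K=(\beta J,\beta hg)$ for the disorder.
We extend $K$ and the spins periodically to $\Z^d$.
A {\it periodic metastate} is any limit point $\prob$, as $L\to\infty$, of the law of $(K,G_L)$, see \cite{aizenman-wehr, newman-stein}.
It is a translation invariant law of a pair $(K,\rho)$, where $\rho$ is a Gibbs state for $K$ on $\Sigma=\{-1,+1\}^{\Z^d}$.

The {\it pure state} $\pi_\sigma$ of a configuration $\sigma$ is the limit of the Gibbs measures in the cubes $[-n,n]^d$ with boundary condition $\sigma$.
It exists for $\rho$-almost all $\sigma$, and $\rho=\int\pi_\sigma\,\rho(d\sigma)$ is the extremal decomposition of $\rho$ \cite[Chapter 7]{georgii}.
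When $h=0$, we always replace $\pi_\sigma$ by its average with its global spin flip, so that a pair of opposite states counts as one state.
The {\it weight} of a pure state $\pi$ is $\rho\{\sigma:\pi_\sigma=\pi\}$.
We extend $\prob$ to replicas $\sigma^1,\sigma^2,\dots$, which are IID with law $\rho$ given $(K,\rho)$, and we put $\pi^l=\pi_{\sigma^l}$.

Our starting point is the work of Arguin and Kistler \cite{arguin-kistler} on the Random Energy Model (REM) in a random field.
They showed that, given the field, the extremal energies form a Poisson process with exponential density after a random recentering, and that the Gibbs weights are Poisson-Dirichlet.
The same picture, with pure states in place of configurations, is the basic postulate of replica symmetry breaking \cite{mpv}.
In the REM it comes from the independence of the energies. The question is whether it holds in a spin glass with short-range interactions, where nothing of the sort is built in.

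For the model \eqref{eqn: H}, Arguin, Newman and Stein \cite{ans} gave analytical evidence that a countably infinite mixture of pure states must have Poisson-Dirichlet weights.
Read \cite{read} proved this for lattice models with mixed $p$-spin interactions, by stochastic stability.
The usual route to such statements needs identities for all the powers of an overlap.
Nearest-neighbor couplings only supply the first power \cite{contucci-giardina, arguin-damron}, and this is not enough:
two independent REMs put side by side satisfy the identities for the first power, but the products of their weights are not Poisson-Dirichlet.
We prove the Poisson-Dirichlet law for \eqref{eqn: H} itself.

Our first result concerns the weight $W$ of the pure state $\pi^1$ of a sample. Define
\begin{equation}
\label{eqn: zeta}
\zeta:=1-\E W=\prob(\pi^1\neq\pi^2)\ .
\end{equation}

\begin{thm}
\label{thm: beta}
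Let $d\geq2$, $\beta>0$ and $h\geq 0$. In every periodic metastate, $W$ is independent of $(K,\sigma^1)$, and one of the following holds.
\begin{enumerate}
\item[(i)] $\zeta=0$, and $\rho$ is a.s. a single pure state.
\item[(ii)] $0<\zeta<1$, and $W$ has the law $\mathrm{Beta}(1-\zeta,\zeta)$.
\item[(iii)] $\zeta=1$, and a.s. every pure state has weight zero.
\end{enumerate}
Moreover, for given $d,\beta,h$, all the periodic metastates with $\zeta<1$ have the same $\zeta$.
\end{thm}

In particular, a mixture of finitely many states is trivial, and atoms never coexist with a continuous part.
The second result describes case (ii).
Recall that the Poisson-Dirichlet law $\mathrm{PD}(\zeta)$ is the law of the sequence $e^{z_i}/\sum_je^{z_j}$, where $z_1>z_2>\dots$ are the points of a Poisson process with intensity $\zeta e^{-\zeta z}dz$.

\begin{thm}
\label{thm: poisson}
Suppose $0<\zeta<1$. Then almost surely
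$$
\rho=\sum_{i\geq1}w_i\,\rho_i\ ,\qquad w_1>w_2>\dots>0\ ,
$$
with distinct pure states $\rho_i$. The sequence $(w_i)$ has the law $\mathrm{PD}(\zeta)$ and is independent of $(K,\rho_1,\rho_2,\dots)$.
The limits
$$
\Gamma=\lim_{m\to\infty}\frac1m\sum_{i\leq m}\delta_{\rho_i}\ ,\qquad r_\infty=\lim_{i\to\infty}\Big(\log w_i+\frac{\log i}{\zeta}\Big)
$$
exist a.s., and given $(K,\Gamma)$, the points $(\log w_i-r_\infty,\ \rho_i)$ form a Poisson process with intensity $\zeta e^{-\zeta z}dz\otimes\Gamma(d\pi)$.
\end{thm}

Up to a common constant, $-\beta^{-1}\log w_i$ is the free energy of the state $\rho_i$.
The free energies thus behave as the energies of a REM with critical inverse temperature $\zeta\beta$, and they carry no information on the states to which they belong.
As in \cite{arguin-kistler}, the statement holds for almost every realization of the disorder, and the recentering is random.

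The theorems have a consequence for the link overlap
$$
Q(\sigma,\sigma'):=\lim_{n\to\infty}\frac{1}{|\mathcal N_n|}\sum_{\{x,y\}\in \mathcal N_n}\sigma_x\sigma_y\sigma'_x\sigma'_y\ ,
$$
where $\mathcal N_n$ is the set of nearest-neighbor pairs in $[-n,n]^d$. The overlaps $Q_{l,l'}=Q(\sigma^l,\sigma^{l'})$ exist a.s. by the ergodic theorem.

\begin{cor}
\label{cor: overlap}
There is a constant $\qea$ such that a.s. $Q_{1,2}=\qea$ if $\pi^1=\pi^2$, and $Q_{1,2}<\qea$ otherwise. In particular $\prob(Q_{1,2}=\qea)=1-\zeta$.
If $Q_{1,2}$ takes at most two values other than $\qea$, then the array $(Q_{l,l'})_{l\neq l'}$ satisfies all the Ghirlanda-Guerra identities. It is then ultrametric and has the law of the overlap array of a Ruelle cascade.
\end{cor}

We stress what is not proved. We do not determine $\zeta$: the droplet theory \cite{fisher-huse} predicts case (i) (see also \cite{itoi-sakamoto} on the self-averaging of overlaps), while replica symmetry breaking predicts case (ii) in the glassy phase.
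We do not exclude case (iii), and we do not prove ultrametricity when the overlap takes more values.

\begin{rem}
The three results hold, and are proved below, for any independent centered Gaussian pair couplings with translation invariant variances such that $\sum_y\E J_{0y}^2<\infty$.
We only ask that the variances be positive for nearest neighbors if $d\geq2$, and for all pairs if $d=1$. On $\Lambda_L$ one keeps the pairs at $\ell^\infty$-distance less than $L/2$.
This class contains the power-law chains, for which replica symmetry breaking is the subject of the recent works \cite{ring, powerlaw}.
\end{rem}

The proof looks at the system from the first replica.
After the gauge transformation that sends $\sigma^1$ to the all-plus configuration, the couplings $k$ have a log-concave law.
This observation is not ours. It is used in \cite[Section 4]{highdim} to prove that the free energy is concave in the variances, and a related Gaussian convexity appears in \cite{chen}.
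It easily implies that $k$ is ergodic, hence independent of the weights.
Now change a single coupling. Each weight is multiplied by a factor $1+ry$, where $r$ is a real parameter and $y$ is the difference between the value of the bond in that state and in the state of $\sigma^1$.
The independence gives identities in $r$, which we continue to the imaginary axis.
As $r\to i\infty$, the state of $\sigma^1$ is suppressed relative to {\it all} the others, because two distinct states differ on every nearest-neighbor bond, cf. Lemma \ref{lem: ties}.
This is the step that fails for two decoupled systems.
The limit is controlled by an inequality derived from Pr\'ekopa's theorem, cf. Proposition \ref{prop: concave}, and fractional powers of the weights are used to avoid cancellations, cf. Proposition \ref{prop: negative}.
The passage from an invariance under reweighting to identities for replicas is in the spirit of \cite{panchenko-um}.
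\\

We use the following notation. The set $\B$ of {\it bonds} consists of the interacting pairs and, if $h>0$, of the single sites.
For $e\in\B$, let $\sigma_e=\prod_{x\in e}\sigma_x$ and let $v_e>0$ be the variance of $K_e$, so that $\beta H_L=\sum_eK_e\sigma_e$.
We write $\mu(f)$ for the integral of $f$ against $\mu$.
If $\xi\in\R^\B$ has finite support, then $\xi\cdot\tau=\sum_e\xi_e\tau_e$, and $\mu^\xi$ is the probability measure proportional to $e^{\xi\cdot\tau}\mu(d\tau)$.
Finally, $(x)_j=x(x+1)\cdots(x+j-1)$.

\section{Proof of Theorem \ref{thm: beta}}

Let $k_e:=K_e\sigma^1_e$, and let $\mu$ be the image of $\rho$ under the sitewise multiplication $\sigma\mapsto\sigma\sigma^1$.
Since the couplings are symmetric, a change of variables shows the following on the torus.
The configuration $\sigma^1$ is uniform and independent of $k$, the measure $\mu$ is the Gibbs measure with couplings $k$, and $k$ has the density
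\begin{equation}
\label{eqn: density}
2^{|\Lambda_L|}\ \varphi(k)\ \frac{\exp\sum_ek_e}{Z_L(k)}\ ,\qquad Z_L(k)=\sum_\tau e^{k\cdot\tau}\ ,
\end{equation}
where $\varphi$ is the Gaussian density of $K$.
The triple $(\sigma^1,k,\mu)$ converges in law along the subsequence that defines $\prob$. Hence $\sigma^1$ is independent of $(k,\mu)$ under $\prob$.
We write $\nu$ for the law of $k$ under $\prob$, and $\prob_k$, $\E_k$ for the conditional law and expectation given $k$.

Because $\log Z_L$ is convex, \eqref{eqn: density} is a Gaussian density times a log-concave function.
We use two standard properties of such a density.
First, $\mathrm{Var}(\sum_{e\in S}k_e)\leq\sum_{e\in S}v_e$ for any set $S$ of bonds \cite{brascamp-lieb}.
Second, an $\ell$-Lipschitz function deviates from its mean by more than $\varepsilon$ with probability at most $2\exp(-\varepsilon^2/(2\ell^2\max_ev_e))$, see \cite[Chapter 5]{ledoux}.

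When the range is infinite, the Gibbs property needs a word.
Gaussian integration by parts gives $0\leq\E k_e\leq v_e$ on the torus.
With the variance bound, this shows that for a finite set $B$ and $x\in B$, the tails of the series $\sum_{y\notin B}K_{xy}\sigma^1_y$ are small in $L^2$, uniformly in $L$.
These series thus converge $\prob$-a.s. along a fixed sequence of cubes, which depends only on the variances.
The Gibbs kernel in $B$ is a Lipschitz function of their sums, so the DLR equations pass to the limit, and $\pi_\sigma$ is defined as before.

In all cases, $\pi_\sigma$ is a measurable function of $(K,\sigma)$. It is a version of the conditional law of $\rho$ given the tail $\sigma$-field, symmetrized if $h=0$.
Therefore, almost surely, it commutes with translations and gives positive mass to all cylinders. By definition it also commutes with gauge transformations.

In the rest of this section, $\pi_\tau$ is the pure state of $\tau$ for the couplings $k$, and $\pi^+$ is that of the all-plus configuration.
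Note that $\pi^+$ {\it is a function of $k$}.
The weights $w(\pi):=\mu\{\tau:\pi_\tau=\pi\}$ are those of $\rho$, and $W=w(\pi^+)$.
When $(k,\mu)$ is replaced by $(k+\xi,\mu^\xi)$, the state $\pi_\tau$ becomes $\pi_\tau^\xi$. The map $\pi\mapsto\pi^\xi$ is injective, so the new weight of $\pi^\xi$ is
\begin{equation}
\label{eqn: reweight}
w(\pi)\ \frac{\pi(e^{\xi\cdot\tau})}{\mu(e^{\xi\cdot\tau})}\ .
\end{equation}
We call a function of $(k,\mu)$ {\it invariant} if it is a.s. unchanged by translations. Examples are $W$ and $\sum_\pi w(\pi)^a$ for $a>0$.

\begin{lem}
\label{lem: ergodic}
The law $\nu$ is ergodic under translations, and it is the same for all periodic metastates. Every invariant function of $(k,\mu)$ is independent of $k$.
\end{lem}
\begin{proof}
Let $B$ be a cube, let $\partial B$ be the set of pairs in $\B$ with exactly one site in $B$, and let $\nu_B$ be the analogue of \eqref{eqn: density} for $B$ with free boundary condition.
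On a large torus, Jensen's inequality gives
$$
Z_L(k)\geq Z_B(k)\,Z_{\Lambda_L\setminus B}(k)\,\exp\sum_{e\in\partial B}k_em_e\ ,
$$
where $m_e\in[-1,1]$ is the Gibbs average of $\tau_e$ once the bonds of $\partial B$ are removed.
Insert this in \eqref{eqn: density}, and integrate the couplings of $\partial B$ and then those outside $B$.
We find that the law of $(k_e)_{e\subset B}$ is at most $\exp(2\sum_{e\in\partial B}v_e)\,\nu_B$.
This bound passes to $\nu$, and its prefactor is $e^{o(|B|)}$.

Let $f$ be a bounded Lipschitz function of finitely many $k_e$, and let $f_B$ be the average of those translates of $f$ that depend only on bonds inside $B$.
The Lipschitz constant of $f_B$ is $O(|B|^{-1/2})$. By concentration under $\nu_B$,
$$
\nu\big(|f_B-\nu_B(f_B)|>\varepsilon\big)\leq 2\exp\big(o(|B|)-c\,\varepsilon^2|B|\big)\to0\qquad\text{as }B\uparrow\Z^d .
$$
On the other hand, $f_B$ converges to the conditional expectation of $f$ given the invariant $\sigma$-field.
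This conditional expectation is therefore the constant $\lim_B\nu_B(f_B)$, which proves the first assertion.
If $F$ is bounded and invariant, then $\E_kF$ is an invariant function of $k$, hence a constant.
\end{proof}

Since $\sigma^1$ is independent of $(k,\mu)$, the lemma shows that $W$ is independent of $(K,\sigma^1)$.
We next record the effect of a local change of the couplings.

\begin{lem}
\label{lem: shift}
Let $\xi$ have finite support and put $D_\xi(k)=\exp\sum_e\big(\xi_e-\xi_ek_e/v_e-\xi_e^2/(2v_e)\big)$. For every measurable $F\geq0$,
\begin{equation}
\label{eqn: shift}
\E F(k,\mu)=\E\left[F(k+\xi,\mu^\xi)\ \frac{D_\xi(k)}{\mu(e^{\xi\cdot\tau})}\right].
\end{equation}
If $F$ is moreover invariant and integrable, then almost surely
\begin{equation}
\label{eqn: invariance}
\E_k\left[\frac{F(k+\xi,\mu^\xi)}{\mu(e^{\xi\cdot\tau})}\right]=\E F\cdot\E_k\left[\frac{1}{\mu(e^{\xi\cdot\tau})}\right].
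\end{equation}
\end{lem}
\begin{proof}
On the torus, \eqref{eqn: shift} is the change of variables $k\to k+\xi$ in \eqref{eqn: density}, because $Z_L(k+\xi)=Z_L(k)\mu(e^{\xi\cdot\tau})$.
It passes to the limit when $F$ is a continuous, compactly supported function of a finite marginal of $\mu$ and of finitely many couplings, including those in the support of $\xi$.
Such functions determine the measures on both sides.

Now let $F$ be invariant and let $u\geq 0$ be bounded and measurable. By Lemma \ref{lem: ergodic}, $\E[u(k)F]=\E F\cdot\E u(k)$.
Apply \eqref{eqn: shift} to $u(k)F$ and to $u(k)$. Since $u$ is arbitrary and $D_\xi>0$, we get \eqref{eqn: invariance}.
\end{proof}

The following proposition is our main a priori estimate. Its point is that $\psi$ is arbitrary: it need not be a term of the Hamiltonian, nor even a local function.

\begin{prop}
\label{prop: concave}
For $\nu$-almost all $k$, the functional
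$$
\Phi_k(\psi):=\log\E_k\left[\frac1{\mu(e^\psi)}\right]
$$
is concave on the bounded Borel functions $\psi:\Sigma\to\R$. In particular, for all such $\psi$,
\begin{equation}
\label{eqn: tangent}
\E_k\left[\frac1{\mu(e^\psi)}\right]\leq\exp\big(-\E_k\,\mu(\psi)\big)\ .
\end{equation}
\end{prop}
\begin{proof}
Fix a finite set $A\subset\B$, and let $\psi$ depend on finitely many spins. On a large torus, define
$$
f_L(k_A,\psi)=2^{|\Lambda_L|}\int\varphi(k_{A^c})\ \frac{\exp\sum_ek_e}{\sum_\tau\exp(k\cdot\tau+\psi(\tau))}\ dk_{A^c}\ .
$$
The integrand is jointly log-concave in $(k_{A^c},\psi)$.
By Pr\'ekopa's theorem \cite{prekopa}, which says that the marginals of a log-concave function are log-concave, $f_L(k_A,\cdot)$ is log-concave for each $k_A$.

By \eqref{eqn: density}, the expectation of $u(k_A)/\mu(e^\psi)$ on the torus is $\int u(k_A)f_L(k_A,\psi)\varphi(k_A)\,dk_A$.
It converges along the subsequence for every bounded continuous $u$, and for $u=1$ it lies between $e^{-\|\psi\|_\infty}$ and $e^{\|\psi\|_\infty}$.
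In addition, the partial derivatives of $\log f_L$ in $k_A$ lie in $[0,2]$.
By the Arzel\`a-Ascoli theorem, $f_L(k_A,\psi)$ converges for every $k_A$ to a positive limit $f(k_A,\psi)$, and
$$
\E\big[1/\mu(e^\psi)\,\big|\,k_A\big]=f(k_A,\psi)/f(k_A,0)\ .
$$
The right-hand side is log-concave in $\psi$.
Let $A\uparrow\B$. By martingale convergence, for almost all $k$, $\Phi_k$ is midpoint concave on the countable set of local functions with rational values.

Fix such a $k$. A bounded Borel function $\psi$ is the limit, almost everywhere for the measure $\E_k\mu$, of a uniformly bounded sequence $\psi_n$ from this set.
Then $\mu(e^{\psi_n})\to\mu(e^\psi)$ $\prob_k$-a.s., and $\Phi_k(\psi_n)\to\Phi_k(\psi)$.
Thus $\Phi_k$ is midpoint concave on all bounded Borel functions. It is concave because it is $1$-Lipschitz for the supremum norm.
Finally, $s\mapsto\Phi_k(s\psi)$ vanishes at $0$ with derivative $-\E_k\mu(\psi)$, and \eqref{eqn: tangent} says that it lies below its tangent.
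\end{proof}

The exceptional set does not depend on $\psi$, so we may let $\psi$ depend on $k$. In particular, $\psi(\tau)$ may be any bounded measurable function of $\pi_\tau$ and $\pi^+$.

From now on, fix a nearest-neighbor bond $e$ and define
$$
y(\pi):=\pi(\tau_e)-\pi^+(\tau_e)\ ,\qquad Y:=\mu(\tau_e)-\pi^+(\tau_e)=\int y(\pi_\tau)\,\mu(d\tau)\ .
$$
Both take values in $[-2,2]$. The connectivity of the lattice enters through the next lemma only.

\begin{lem}
\label{lem: ties}
Almost surely, $\mu\{\tau:\pi_\tau\neq\pi^+,\ y(\pi_\tau)=0\}=0$.
\end{lem}
\begin{proof}
Let $\pi$ and $\pi'$ be probability measures on $\Sigma$ that give positive mass to all cylinders, and are flip invariant if $h=0$.
We first show that
\begin{equation}
\label{eqn: separate}
\pi^\xi(\tau_e)=\pi'^{\,\xi}(\tau_e)\ \text{ for all finitely supported $\xi$}\quad\Longrightarrow\quad\pi=\pi'\ .
\end{equation}
There are cubes $B$ exhausting $\Z^d$ which have a Hamiltonian cycle made of bonds and passing through $e$.
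Indeed, for $d\geq2$ a cube of even side has a nearest-neighbor Hamiltonian cycle, and a lattice isometry sends an edge of this cycle at a central site to $e$.
For $d=1$, take an interval and join its endpoints.
List the sites of $B$ along the cycle as $x_1,\dots,x_n$, with $e=\{x_1,x_n\}$.

Fix $i<n$ and $\eta\in\{-1,+1\}^B$, and let $\eta'$ be $\eta$ with the spins $x_1,\dots,x_i$ flipped.
Let $T$ consist of the bonds of the cycle other than $e$ and $\{x_i,x_{i+1}\}$, together with the bond $\{x_n\}$ if $h>0$.
Take $\xi_b=t\eta_b$ for $b\in T$ and $\xi_b=0$ otherwise, and let $t\to\infty$.
Then $\pi^\xi$ tends to $\pi$ conditioned on $\tau_b=\eta_b$ for all $b\in T$.
On $B$, this leaves the configurations $\eta$ and $\eta'$, and their global flips if $h=0$.
Since $\eta'_e=-\eta_e$, the assumption in \eqref{eqn: separate} gives $\pi(\eta)/\pi(\eta')=\pi'(\eta)/\pi'(\eta')$ for the probabilities of the cylinders.
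So the ratio $\pi(\eta)/\pi'(\eta)$ is unchanged by flipping $x_1,\dots,x_i$ for any $i<n$, hence by flipping any single site other than $x_n$.
By reversing the cycle, it is also unchanged by flipping $x_n$. It is thus constant, and equal to $1$. This proves \eqref{eqn: separate}.

For a finite $A\subset\B$, let $N_A$ be the set of pairs $(\pi,\pi')$ for which the function $\xi\mapsto\pi^\xi(\tau_e)-\pi'^{\,\xi}(\tau_e)$ on $\R^A$ vanishes at $0$ but not identically.
This function is real analytic. Therefore, for any pair $(\pi,\pi')$, the set of $\xi\in\R^A$ such that $(\pi^\xi,\pi'^{\,\xi})\in N_A$ has Lebesgue measure zero.
Put $F(k,\mu)=\mu\{\tau:(\pi^+,\pi_\tau)\in N_A\}$. The measures $\mu^\xi$ and $\mu$ are equivalent, so by Fubini's theorem there is a $\xi$ such that $F(k+\xi,\mu^\xi)=0$ a.s.
By \eqref{eqn: shift}, $F=0$ a.s.
The lemma follows from \eqref{eqn: separate} by taking the union over $A$.
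\end{proof}

We now specialize Lemma \ref{lem: shift} to the vector $\xi$ equal to $s$ on $e$ and to $0$ elsewhere.
Put $r=\tanh s/(1+\pi^+(\tau_e)\tanh s)$, a function of $s$ and $k$. Then
$$
\pi(e^{s\tau_e})=\pi^+(e^{s\tau_e})\,(1+ry(\pi))\ ,\qquad\mu(e^{s\tau_e})=\pi^+(e^{s\tau_e})\,(1+rY)\ .
$$
By \eqref{eqn: reweight}, the new weights are $w(\pi)(1+ry(\pi))/(1+rY)$, and $W$ becomes $W/(1+rY)$.
Let $F\geq 0$ be an integrable function of $W$ and of the collection of weights, and let $F_r$ be its value at the new weights.
The factor $\pi^+(e^{s\tau_e})$ depends on $k$ only and cancels in \eqref{eqn: invariance}. Taking all rational $s$, we get for almost all $k$
\begin{equation}
\label{eqn: one bond}
\E_k\left[\frac{F_r}{1+rY}\right]=\E F\cdot\E_k\left[\frac1{1+rY}\right]\qquad\text{for a set of real $r$ accumulating at $0$.}
\end{equation}

We want to let $r\to i\infty$, which amounts to looking at the event that $Y$ is very small.
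This happens when $W$ is close to $1$, but it could also result from cancellations between the other states.
The next proposition shows that cancellations do not change the exponent.

\begin{prop}
\label{prop: negative}
Suppose $0<\zeta<1$. For almost all $k$, we have $\E_k|Y|^{-b}<\infty$ for every $0<b<\zeta$.
\end{prop}
\begin{proof}
Write $p=1-\zeta$, so that $\E_kW=p$ by Lemma \ref{lem: ergodic}.
For $0<\varepsilon<1$, apply \eqref{eqn: tangent} to $\psi(\tau)=\log(1/\varepsilon)\,1_{\{\pi_\tau=\pi^+\}}$. On the event $W\leq\varepsilon$ we have $\mu(e^\psi)\leq2$. Hence
$$
\prob_k(W\leq\varepsilon)\leq2\varepsilon^p\ .
$$
In particular $\E W^{-p/2}<\infty$. Also $W>0$ a.s., which means that the weights sum to $1$ a.s.

Fix a rational $\theta\in(0,1)$, and let $a=1-\theta p/2$ and
$$
F=\frac{W^{a-1}}{\sum_\pi w(\pi)^a}\ .
$$
Since $W$ is a size-biased pick among the weights, $\E\sum_\pi w(\pi)^a=\E W^{a-1}<\infty$.
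The denominator of $F$ is thus finite and at least $1$, so that $0<\E F<\infty$.
For this choice, \eqref{eqn: one bond} reads
\begin{equation}
\label{eqn: sector}
\E_k\left[\frac{W^{a-1}}{\sum_\pi w(\pi)^a\,(1+ry(\pi))^a}\right]=\E F\cdot\E_k\left[\frac1{1+rY}\right].
\end{equation}
In the strip $|\mathrm{Re}\,r|<1/2$, the numbers $1+ry(\pi)$ have positive real part. Their principal $a$-th powers therefore have arguments in $(-a\pi/2,a\pi/2)$.
With $c_a=\cos(a\pi/2)>0$, and by the subadditivity of $x\mapsto x^a$,
\begin{equation}
\label{eqn: no cancellation}
\begin{aligned}
\Big|\sum_\pi w(\pi)^a(1+ry(\pi))^a\Big|&\geq c_a\sum_\pi w(\pi)^a\,|1+ry(\pi)|^a\\
&\geq c_a\Big(\sum_\pi w(\pi)\,|1+ry(\pi)|\Big)^a .
\end{aligned}
\end{equation}
The last expression is at least $c_a(1-2|\mathrm{Re}\,r|)^a$. So both sides of \eqref{eqn: sector} are analytic in the strip, and the identity holds there.

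Take $r=iR$ with $R>1$, and put $X_R=\int|1+iRy(\pi_\tau)|\,\mu(d\tau)\geq1$.
The real part of $1/(1+iRY)$ is $1/(1+R^2Y^2)$. By \eqref{eqn: sector}, \eqref{eqn: no cancellation} and H\"older's inequality,
$$
\frac{c_a\,\E F}{2}\ \prob_k\big(|Y|\leq1/R\big)\leq\E_k\big[W^{a-1}X_R^{-a}\big]\leq\big(\E_kW^{-p/2}\big)^\theta\,\big(\E_kX_R^{-1}\big)^{1-\theta}\ ,
$$
where we used $a\geq1-\theta$ and $X_R\geq1$.
We bound the last factor with \eqref{eqn: tangent}:
$$
\E_kX_R^{-1}\leq\exp\left(-\E_k\int\log|1+iRy(\pi_\tau)|\ \mu(d\tau)\right).
$$
As $R\to\infty$, the ratio $\log|1+iRy|/\log R$ converges boundedly to $1_{\{y\neq0\}}$.
By Lemma \ref{lem: ties}, $\E_k\,\mu\{\tau:y(\pi_\tau)\neq0\}=1-\E_kW=\zeta$. Therefore
$$
\prob_k\big(|Y|\leq1/R\big)\leq R^{-(1-\theta)\zeta+o(1)}\ .
$$
The claim follows since $\theta$ is arbitrarily small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: beta}]
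The independence was noted after Lemma \ref{lem: ergodic}. If $\zeta=0$ then $W=1$ a.s., and if $\zeta=1$ then $W=0$ a.s. These are the cases (i) and (iii).
Suppose $0<\zeta<1$, and let $c_j=\E W^j$ for $j\geq 1$. With $F=W^j$, equation \eqref{eqn: one bond} becomes
$$
\E_k\big[W^j(1+rY)^{-j-1}\big]=c_j\,\E_k\big[(1+rY)^{-1}\big]\ .
$$
Comparing the coefficients of $r^n$ gives
$$
\E_k[W^jY^n]=c_j\binom{n+j}{j}^{-1}\E_k[Y^n]\ ,\qquad n\geq0\ .
$$
The inverse binomial coefficient is the $n$-th moment of a variable $U_j$ with law $\mathrm{Beta}(1,j)$, which we take independent of everything else.
A finite measure on $[-2,2]$ is determined by its moments. Hence $\E_k[W^jf(Y)]=c_j\E_k[f(U_jY)]$ for every Borel $f\geq0$.
For $f(y)=|y|^{-b}$ with $0<b<1$, this is
\begin{equation}
\label{eqn: mellin}
\E_k\big[W^j|Y|^{-b}\big]=c_j\ \frac{j!}{(1-b)_j}\ \E_k|Y|^{-b}\ .
\end{equation}

Fix a typical $k$ and let $b<\zeta$. By Proposition \ref{prop: negative}, we can define a probability measure proportional to $|Y|^{-b}\,d\prob_k$.
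By \eqref{eqn: mellin}, the $j$-th moment of $W$ under this measure is $c_j\,j!/(1-b)_j$.
For $j=1$ it equals $(1-\zeta)/(1-b)$, which tends to $1$ as $b\uparrow\zeta$.
Since $0\leq W\leq1$, all the moments then tend to $1$. We conclude that
$$
c_j=\frac{(1-\zeta)_j}{j!}\ ,\qquad j\geq1\ .
$$
These are the moments of the law $\mathrm{Beta}(1-\zeta,\zeta)$.

It remains to compare metastates. If $\E_k|Y|^{-b}<\infty$ for some $b\in(0,1)$, then \eqref{eqn: mellin} with $j=1$ and $W\leq1$ give $b\leq\zeta$.
Thus, for $0<\zeta<1$ and almost all $k$, $\zeta$ is the supremum of the $b\in(0,1)$ such that $\E_k|Y|^{-b}<\infty$.
With the convention $\sup\emptyset=0$, the same is true for $\zeta=0$, since then $Y=0$.
Now \eqref{eqn: shift} shows that $D_\xi(k)\,\E_k[1/\mu(e^{\xi\cdot\tau})]$ is the density, with respect to $\nu$, of the law of $k-\xi$.
So $\nu$ determines $\E_k[1/(1+rY)]$ for the values of $r$ in \eqref{eqn: one bond}, and hence the law of $Y$ given $k$.
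By Lemma \ref{lem: ergodic}, $\nu$ does not depend on the metastate.
\end{proof}

\section{Proof of Theorem \ref{thm: poisson}}

We will see that the Beta law makes $\Phi_k$ linear along one line.
A concave function that is linear along a line is affine along all the parallel lines.
This turns a statement on a single weight into a Ghirlanda-Guerra identity with arbitrary test functions.

\begin{lem}
\label{lem: GG}
Let $\chi(k,\tau)$ be bounded and measurable. Suppose that for some constant $c$ and almost all $k$, we have $\Phi_k(s\chi(k,\cdot))=-cs$ for all $s\in\R$.
Put $\chi_l=\chi(k,\sigma^l\sigma^1)$. Then for every $n\geq1$,
\begin{equation}
\label{eqn: GG}
\E\big[\chi_{n+1}\,\big|\,K,\sigma^1,\dots,\sigma^n\big]=\frac1n\Big(c+\sum_{l=2}^n\chi_l\Big)\ .
\end{equation}
\end{lem}
\begin{proof}
Fix a typical $k$. For a bounded $\psi$ and $0<t<1$, Proposition \ref{prop: concave} gives
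$$
\Phi_k(t\psi+s\chi)\geq t\,\Phi_k(\psi)+(1-t)\,\Phi_k\Big(\frac{s\chi}{1-t}\Big)=t\,\Phi_k(\psi)-cs\ .
$$
Letting $t\uparrow1$, we get $\Phi_k(\psi+s\chi)\geq\Phi_k(\psi)-cs$.
The same inequality for $\psi+s\chi$ and $-s$ shows that equality holds. Differentiating at $s=0$,
$$
\E_k\left[\frac{\mu(\chi e^\psi)}{\mu(e^\psi)^2}\right]=c\ \E_k\left[\frac1{\mu(e^\psi)}\right].
$$
Take $e^\psi=1-uf$, with $f$ bounded and $u$ small, and compare the coefficients of $u^{n-1}$:
$$
\E_k\Big[n\,\mu(\chi)\,\mu(f)^{n-1}-(n-1)\,\mu(\chi f)\,\mu(f)^{n-2}-c\,\mu(f)^{n-1}\Big]=0\ .
$$
The configurations $\tau^l=\sigma^l\sigma^1$, $l\geq2$, are IID with law $\mu$ given $(\sigma^1,k,\mu)$.
The last display thus says that, under $\prob_k$, the variable $n\chi_{n+1}-c-\sum_{l=2}^n\chi_l$ is orthogonal to $f(\tau^2)\cdots f(\tau^n)$ for every $f$.
Its conditional expectation given $(\tau^2,\dots,\tau^n)$ is a symmetric function of these variables, so it vanishes by polarization.
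Finally, $\sigma^1$ is independent of $(k,\tau^2,\tau^3,\dots)$, and $(\sigma^1,k,\tau^2,\dots,\tau^n)$ generates the same $\sigma$-field as $(K,\sigma^1,\dots,\sigma^n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: poisson}]
Let $\chi(k,\tau)=1_{\{\pi_\tau=\pi^+\}}$, so that $\chi_l=1_{\{\pi^l=\pi^1\}}$.
By Theorem \ref{thm: beta}, $\E_k[(1-uW)^{-1}]=\sum_ju^j(1-\zeta)_j/j!=(1-u)^{\zeta-1}$ for $|u|<1$, and hence for all $u<1$ by analyticity.
With $u=1-e^s$, this is $\Phi_k(s\chi)=-(1-\zeta)s$.
Lemma \ref{lem: GG} and the exchangeability of the replicas then give the following rule.
Suppose that $\pi^1,\dots,\pi^n$ take $m$ distinct values, with multiplicities $n_1,\dots,n_m$.
Given $(K,\sigma^1,\dots,\sigma^n)$, the state $\pi^{n+1}$ is
\begin{equation}
\label{eqn: restaurant}
\text{the $i$-th value with probability }\frac{n_i-\zeta}{n}\ ,\qquad\text{a new value with probability }\frac{m\zeta}{n}\ .
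\end{equation}

Let $\Pi$ be the partition of $\{1,2,\dots\}$ in which $l$ and $l'$ are in the same block if $\pi^l=\pi^{l'}$.
By \eqref{eqn: restaurant}, $\Pi$ is the Chinese restaurant process with parameters $(\zeta,0)$.
It is known that this partition has infinitely many blocks, that their frequencies sum to one, and that the ranked frequencies have the law $\mathrm{PD}(\zeta)$, see \cite[Chapters 3 and 4]{pitman}.
By the law of large numbers, the frequencies are the weights of the pure states. This gives the decomposition of $\rho$ and the law of $(w_i)$.

We turn to the states. Let $(A_1,\dots,A_m)$ be an ordered partition of $\{1,\dots,n\}$ with sizes $n_1,\dots,n_m$.
Let $M_{n_1,\dots,n_m}$ be the joint law of $K$ and of the states of the replicas in $A_1,\dots,A_m$, restricted to the event that $\Pi$ induces this partition.
By exchangeability, this measure depends only on the sizes, and $M_{1,\dots,1}$ is symmetric in the $m$ states.
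By \eqref{eqn: restaurant}, increasing $n_i$ by one multiplies it by the constant $(n_i-\zeta)/n$.
So all the measures with $m$ indices are proportional to a single probability measure $\overline M_m$.
The second part of \eqref{eqn: restaurant} shows that $\overline M_m$ is a marginal of $\overline M_{m+1}$.

Let $\tilde\rho_1,\tilde\rho_2,\dots$ be the distinct states among the $\pi^l$, in order of appearance.
We have shown that, given the restriction of $\Pi$ to $\{1,\dots,n\}$, and on the event that it has at least $m$ blocks, $(K,\tilde\rho_1,\dots,\tilde\rho_m)$ has the law $\overline M_m$.
Let $n\to\infty$. It follows that $(K,(\tilde\rho_i))$ is independent of $\Pi$, and that $(\tilde\rho_i)$ is exchangeable given $K$.
The sequence $(\rho_i)$ is obtained from $(\tilde\rho_i)$ by a permutation that is a function of $\Pi$. It therefore has the same two properties.
In particular, $(K,(\rho_i))$ is independent of $(w_i)$.
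By de Finetti's theorem, $\Gamma$ exists and the $\rho_i$ are IID with law $\Gamma$ given $(K,\Gamma)$.

Finally, represent the weights as $w_i=e^{z_i}/\sum_je^{z_j}$.
The numbers $e^{-\zeta z_i}$ are the arrival times of a Poisson process of rate one, so $i\,e^{\zeta z_i}\to1$ a.s.
Hence $r_\infty=-\log\sum_je^{z_j}$ and $\log w_i-r_\infty=z_i$.
A Poisson process with independent IID marks is Poisson on the product space, which concludes the proof.
\end{proof}

\begin{rem}
If the couplings are changed by a finitely supported $\xi$, then $\rho$ becomes $\rho^\xi$, and up to a common constant each $z_i$ is shifted by $\log\rho_i(e^{\xi\cdot\sigma})$.
The shifted points form a Poisson process with intensity $\zeta e^{-\zeta z}dz\otimes\pi(e^{\xi\cdot\sigma})^\zeta\,\Gamma(d\pi)$.
Thus $\Gamma$ is reweighted by $\pi(e^{\xi\cdot\sigma})^\zeta$ and transported by $\pi\mapsto\pi^\xi$.
This is the reweighting rule that is postulated in the cavity method.
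\end{rem}

\section{The overlap distribution}

\begin{proof}[Proof of Corollary \ref{cor: overlap}]
The overlap $Q(\sigma,\sigma')$ is an even tail function of each of its arguments, and such a function is a.s. equal to its average in the pure state.
Using this for $\sigma^1$ and then for $\sigma^2$, we get by dominated convergence
$$
Q_{1,2}=\lim_{n\to\infty}\frac1{|\mathcal N_n|}\sum_{e\in\mathcal N_n}\pi^1(\sigma_e)\,\pi^2(\sigma_e)\qquad\text{a.s.}
$$
The variables $\pi^1(\sigma_e)^2=\pi^+(\tau_e)^2$ are translation covariant functions of $k$.
By Lemma \ref{lem: ergodic}, their average over $\mathcal N_n$ converges a.s. to a constant, which we call $\qea$. The same holds for $\pi^2$. Therefore
$$
2(\qea-Q_{1,2})=\lim_{n\to\infty}\frac1{|\mathcal N_n|}\sum_{e\in\mathcal N_n}\big(\pi^1(\sigma_e)-\pi^2(\sigma_e)\big)^2\ .
$$
This is zero if $\pi^1=\pi^2$.
On the translation invariant event $\{\pi^1\neq\pi^2\}$, every term is a.s. positive by Lemma \ref{lem: ties}.
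By the ergodic theorem, the limit is an average of conditional expectations of these terms given the invariant $\sigma$-field, so it is a.s. positive on this event. This proves the first assertion.

We next check that Lemma \ref{lem: GG} applies to $\chi(\tau)=\limsup_n|\mathcal N_n|^{-1}\sum_{e\in\mathcal N_n}\tau_e$, for which $\chi_l=Q_{1,l}$.
Use \eqref{eqn: shift} with $F=1$, and with $\xi$ equal to $s/|\mathcal N_n|$ on $\mathcal N_n$ and to $0$ elsewhere.
As $n\to\infty$, the variable $1/\mu(e^{\xi\cdot\tau})$ converges a.s. and boundedly to $1/\mu(e^{s\chi})$.
By the ergodicity of $k$, $D_\xi(k)\to e^{cs}$ a.s. for a constant $c$ that does not depend on $s$.
Moreover, $D_\xi(k)$ is bounded in $L^2$ by Jensen's inequality, because $|k_e|=|K_e|$.
Hence $\E[1/\mu(e^{s\chi})]=e^{-cs}$.
Since $\mu(e^{s\chi})$ is invariant, Lemma \ref{lem: ergodic} gives $\Phi_k(s\chi)=-cs$, first for rational $s$ and then for all $s$ by continuity.

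It follows that the Ghirlanda-Guerra identity
\begin{equation}
\label{eqn: GG overlap}
\E\big[f(Q_{1,n+1})\,\big|\,(Q_{l,l'})_{l,l'\leq n}\big]=\frac1n\Big(\E f(Q_{1,2})+\sum_{l=2}^nf(Q_{1,l})\Big)
\end{equation}
holds for $f(q)=q$; the constant $c$ is identified by taking $n=1$.
It holds for $f(q)=1_{\{q=\qea\}}$ by \eqref{eqn: restaurant} if $0<\zeta<1$, and trivially if $\zeta$ is $0$ or $1$. It also holds for constants.
If $Q_{1,2}$ takes at most two values other than $\qea$, these three functions span all the functions on its support, so that \eqref{eqn: GG overlap} holds for every $f$.
By Panchenko's theorem \cite{panchenko-um}, an exchangeable positive semidefinite array that satisfies \eqref{eqn: GG overlap} for all $f$ and $n$ is ultrametric.
Its off-diagonal entries then have the law of those of the Ruelle cascade with the same overlap distribution, see \cite[Chapter 2]{panchenko}.
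\end{proof}

\begin{thebibliography}{99}

\bibitem{aizenman-wehr} M. Aizenman and J. Wehr, {\it Rounding effects of quenched randomness on first-order phase transitions}, Comm. Math. Phys. 130 (1990), 489--528.

\bibitem{arguin-damron} L.-P. Arguin and M. Damron, {\it Short-range spin glasses and random overlap structures}, J. Stat. Phys. 143 (2011), 226--250.

\bibitem{arguin-kistler} L.-P. Arguin and N. Kistler, {\it Microcanonical analysis of the Random Energy Model in a random magnetic field}, J. Stat. Phys. 157 (2014), 1--16.

\bibitem{ans} L.-P. Arguin, C. M. Newman and D. L. Stein, {\it Thermodynamic identities and symmetry breaking in short-range spin glasses}, Phys. Rev. Lett. 115 (2015), 187202.

\bibitem{brascamp-lieb} H. J. Brascamp and E. H. Lieb, {\it On extensions of the Brunn-Minkowski and Pr\'ekopa-Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation}, J. Funct. Anal. 22 (1976), 366--389.

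\bibitem{chen} W.-K. Chen, {\it A Gaussian convexity for logarithmic moment generating functions with applications in spin glasses}, arXiv:2311.08351.

\bibitem{contucci-giardina} P. Contucci and C. Giardin\`a, {\it Spin-glass stochastic stability: a rigorous proof}, Ann. Henri Poincar\'e 6 (2005), 915--923.

\bibitem{fisher-huse} D. S. Fisher and D. A. Huse, {\it Ordered phase of short-range Ising spin-glasses}, Phys. Rev. Lett. 56 (1986), 1601--1604.

\bibitem{georgii} H.-O. Georgii, {\it Gibbs Measures and Phase Transitions}, 2nd ed., de Gruyter, 2011.

\bibitem{itoi-sakamoto} C. Itoi and Y. Sakamoto, {\it Self-averaging of replica overlaps in the random field Edwards-Anderson model}, arXiv:2606.18752.

\bibitem{ledoux} M. Ledoux, {\it The Concentration of Measure Phenomenon}, Amer. Math. Soc., 2001.

\bibitem{mpv} M. M\'ezard, G. Parisi and M. A. Virasoro, {\it Random free energies in spin glasses}, J. Physique Lett. 46 (1985), 217--222.

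\bibitem{newman-stein} C. M. Newman and D. L. Stein, {\it Metastate approach to thermodynamic chaos}, Phys. Rev. E 55 (1997), 5194--5211.

\bibitem{panchenko-um} D. Panchenko, {\it The Parisi ultrametricity conjecture}, Ann. of Math. 177 (2013), 383--393.

\bibitem{panchenko} D. Panchenko, {\it The Sherrington-Kirkpatrick Model}, Springer, 2013.

\bibitem{pitman} J. Pitman, {\it Combinatorial Stochastic Processes}, Lecture Notes in Math. 1875, Springer, 2006.

\bibitem{prekopa} A. Pr\'ekopa, {\it On logarithmic concave measures and functions}, Acta Sci. Math. (Szeged) 34 (1973), 335--343.

\bibitem{read} N. Read, {\it Structural analysis of Gibbs states and metastates in short-range classical spin glasses: indecomposable metastates, dynamically-frozen states, and metasymmetry}, arXiv:2406.13071.

\bibitem{highdim} {\it The local overlap law for the Edwards-Anderson model in high dimension}, preprint, arXiv:2612.47098.

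\bibitem{ring} {\it Replica symmetry breaking in long-range spin glasses: the Dyson hierarchical model and the one-dimensional ring, with and without a random field}, preprint, arXiv:2612.47081.

\bibitem{powerlaw} {\it Phase transitions in 1D spin glass models with power law interactions with and without a random field}, preprint, arXiv:2612.43423.

\end{thebibliography}

\end{document}
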